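\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\no}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\D}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Global controllability of quasilinear diffusion equations]{Quasilinear diffusion equations in any dimension and their global controllability via a finite-dimensional splitting of radial solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equation $y_t-\dv(a(y)\nabla y)=h$ on a smooth bounded domain of $\R^d$ is globally null controllable, in any time and from any open set, whenever $a$ is bounded between two positive constants and H\"older continuous at the origin. Earlier null controllability theorems for this equation required small initial data. We also prove global approximate controllability, without any continuity assumption on $a$. Both results extend to isotropic gradient-dependent diffusion and to the two-phase Stefan problem. The proof starts from a splitting of one-dimensional solutions into a finite-dimensional slow part and an exponentially small tail, which allows us to create any radial profile in an arbitrarily short time. We then show that profiles created in short times add up, in spite of the nonlinearity. Radial profiles with different centers generate all states.
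\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We answer two linked questions about the quasilinear diffusion problem
\begin{equation}\label{F}
\begin{aligned}
&y_t-\Delta\phi(y)=h,\quad (x,t)\in\Omega\times(0,T),\\
&y(x,0)=y_0(x),\qquad \phi(y)|_{\partial\Omega}=0.
\end{aligned}
\end{equation}
Here $\Omega\subset\R^d$, $d\ge1$, is bounded, open and connected, $\omega\subset\Omega$ is a nonempty open set, and the control $h\in L^2(\omega\times(0,T))$ is extended by zero. All functions are real. With $a=\phi'$, the equation reads $y_t-\dv(a(y)\nabla y)=h$.

The first question is whether every initial state can be steered close to every target at time $T$. The second is whether it can be steered exactly to zero. In both, $y_0$ may be large and $T$ and $\omega$ may be small. We treat at the same time the gradient-dependent problem
\begin{equation}\label{G}
\begin{aligned}
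&y_t-\dv\Big(\phi(|\nabla y|)\frac{\nabla y}{|\nabla y|}\Big)=h,\quad (x,t)\in\Omega\times(0,T),\\
&y(x,0)=y_0(x),\qquad y|_{\partial\Omega}=0.
\end{aligned}
\end{equation}
Throughout, $\phi:\R\to\R$ is continuous and nondecreasing, $\phi(0)=0$, and there are $\ell>0$ and $\Lambda\ge1$ such that
\begin{equation}\label{hyp}
\Lambda^{-1}\le\frac{\phi(s+\ell)-\phi(s)}{\ell}\le\Lambda,\quad s\in\R.
\end{equation}
This covers every measurable diffusivity with $\Lambda^{-1}\le a\le\Lambda$. It also covers the enthalpy form of the two-phase Stefan problem, where
\begin{equation}\label{stefan}
\phi(s)=a_-\min\{s,s_1\}+a_+\max\{s-s_2,0\},\qquad a_\pm>0,\quad 0<s_1<s_2.
\end{equation}

For the heat equation both questions have positive answers \cite{LR95,FI96}. The answers persist under semilinear perturbations that are Lipschitz or slightly superlinear \cite{FPZ95,FZ00b}. With the nonlinearity in the principal part, null controllability was proved by Beceanu \cite{Be03} in one dimension and by Liu and Zhang \cite{LZ12} in any dimension. See also \cite{FLM21} and, for gradient-dependent coefficients, \cite{FLTM}. These theorems are local: the initial state must be small in a strong norm.

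Much less is known for large data. D\'iaz and Ramos \cite{DR97} proved approximate controllability of \eqref{F}, in negative Sobolev spaces, for a class of $\phi$ that are bounded perturbations of a single linear function. They also showed that it fails for $\phi(s)=|s|^{m-1}s$ with $0<m<1$, so the lower bound in \eqref{hyp} cannot simply be dropped. C\^indea and Lacour \cite{CL23} treat approximate controllability to zero for a class of gradient-dependent coefficients by a fixed point method, as well as null controllability for certain singular $p$-Laplacians. To our knowledge, the global null controllability of \eqref{F} in dimension $d\ge2$ has remained open even for $a(y)=2+\tanh y$.

The obstacle is well known. Freezing the coefficient gives a linear equation whose principal part has no regularity that is uniform in the control. Carleman estimates do not cover such equations, and in higher dimensions unique continuation can fail when the principal part is rough \cite{Mi74}.

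Our one-dimensional estimates use the general idea behind the boundary stabilizer of Mantzavinos, \"Ozsar\i{} and Y\i lmaz \cite{MOY25} for the complex Ginzburg-Landau equation. A solution on an interval consists of a finite-dimensional slow part and a fast tail, and only the slow part has to be acted upon. Their controller is computed by a successive elimination, which requires a choice of parameters for which the pivots do not vanish. We use a similar splitting with measurable coefficients, for which neither Fourier modes nor backstepping kernels are available. The number of modes is selected by a pigeonhole argument on ratios of maximal minors, which resemble these pivots. This lets us control \emph{radial} solutions of the nonlinear equation.

The passage from radial to general solutions rests on a short-time superposition principle. A control that quickly drives $0$ to $\psi$ also drives any $y_0$ close to $y_0+\psi$, however large the solution becomes on the way. We can therefore add radial profiles with different centers. No unique continuation theorem for rough coefficients is needed in dimension $d\ge2$.

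Several other ingredients have antecedents. Zhu \cite{Zh26} combines observation on transported finite-dimensional spaces with decay of the distance to them, for the one-dimensional heat equation with a bounded potential. Kukavica \cite{Ku26} uses zero counting on such spaces in the study of inertial manifolds. Measurable time-independent coefficients on an interval were treated in \cite{AE08}. We use the determinants of Karlin and McGregor \cite{KM59}, maximal minors as in \cite{GT01}, and volume contraction as in \cite{CF85}. The gradual enlargement of the set of available directions follows the saturation method \cite{AS05,GHM18}, and our fixed point argument is modeled on \cite{FPZ95}.
\\[2mm]
\textbf{Main results.}
The natural spaces are
\[
(V,H)=(L^2(\Omega),H^{-1}(\Omega))\ \text{ for \eqref{F}},\qquad
(V,H)=(H_0^1(\Omega),L^2(\Omega))\ \text{ for \eqref{G}}.
\]
For $y_0\in H$, each problem has a unique solution $y\in C([0,T];H)\cap L^2(0,T;V)$; see Section \ref{setting-s}. The following theorems apply to both problems.

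\begin{theorem}[Global approximate controllability]\label{app-t}
Assume \eqref{hyp}. For all $T>0$, $\eps>0$ and $y_0,y_1\in H$, there is $h\in L^2(\omega\times(0,T))$ such that $\no{y(T)-y_1}_H\le\eps$. If $\phi$ is bi-Lipschitz and $y_1\in V$, one can achieve $\no{y(T)-y_1}_V\le\eps$.
\end{theorem}

\begin{theorem}[Global null controllability]\label{null-t}
Assume \eqref{hyp}. Suppose that $\partial\Omega$ is of class $C^2$ and that, for some $a_0,\theta>0$,
\begin{equation}\label{hyp0}
\phi(s)=a_0s+O(|s|^{1+\theta})\quad\text{as }s\to0.
\end{equation}
Then, for all $T>0$ and $y_0\in H$, there is $h\in L^2(\omega\times(0,T))$ such that $y(T)=0$.
\end{theorem}

For \eqref{stefan}, Theorem \ref{null-t} says that any configuration of the two phases can be frozen completely and brought exactly to the wall temperature, in any time, by heating and cooling an arbitrarily small region.

\begin{remark}[Scope]
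The proof uses the invariance of the equations under translations and rotations. It does not cover general matrices $a^{ij}(x,y)$ or diffusivities that tend to infinity with $|y|$, and it gives no explicit bound on the control.
\end{remark}

\noindent
\textbf{Structure.} Section \ref{lin-s} contains the auxiliary linear estimates on an interval. Theorem \ref{app-t} is proved in Section \ref{app-s} and Theorem \ref{null-t} in Section \ref{null-s}. Two facts about determinants are proved in Appendices \ref{tp-s} and \ref{piv-s}.

\section{Estimates for the linear problem on an interval}\label{lin-s}

In this section $x$ is a real variable, and we consider
\begin{equation}\label{lin}
u_t=(a(x,t)u_x)_x,\qquad \mu^{-1}\le a\le\mu,
\end{equation}
with $a$ measurable. We extend $a$ by $1$ to the whole plane. Solutions are weak solutions in $L^2_{\rm loc}H^1_{\rm loc}$, and the constants $c,C,C_0,C_1>0$ depend only on $\mu$. Only the following statement will be used later. We prove it in full, since we have no published reference for it.

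\begin{proposition}[Propagation of smallness]\label{uc-p}
Let $J\subset I$ be nonempty open intervals. Let $u_k$ solve \eqref{lin} in $I\times(0,\tau)$ with coefficients $\mu^{-1}\le a_k\le\mu$. Suppose that $(u_k)$ is bounded in $L^2(I\times(0,\tau))$ and tends to zero in distributions on $J\times(0,\tau)$. Then $u_k\to0$ locally uniformly in $I\times(0,\tau)$.
\end{proposition}

We use the following classical facts \cite{Mo64,Ar68}. Interior H\"older norms of solutions are bounded by their $L^2$ norm, uniformly in $a$. There is a continuous fundamental solution $G$ with $\int G(x,t;\xi,s)\,d\xi=1$ and
\begin{equation}\label{gauss}
\frac{1}{C_0\sqrt{t-s}}\,e^{-\frac{C_0(x-\xi)^2}{t-s}}\le G(x,t;\xi,s)\le\frac{C_0}{\sqrt{t-s}}\,e^{-\frac{(x-\xi)^2}{C_0(t-s)}},\quad s<t.
\end{equation}
The operators $U(t,s)f=\int G(\cdot,t;\xi,s)f(\xi)\,d\xi$ solve the Cauchy problem and satisfy $U(t,r)U(r,s)=U(t,s)$.

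The next two lemmas are proved in the appendices.

\begin{lemma}[Positivity of minors]\label{tp-l}
Let $s<t$, $x_1<\dots<x_N$ and $\xi_1<\dots<\xi_N$. Then $\det[G(x_i,t;\xi_l,s)]>0$. Suppose in addition that $t-s=n\in\mathbb N$, that all the points lie in $[-n,n]$, and that the gaps in each family are at least $\frac18$. Then this determinant is at least $e^{-CNn}$.
\end{lemma}

For a continuous function $k$ on a product of two compact metric spaces, which may be finite sets, we write
\[
M_0=1,\qquad M_j=\max\big|\det[k(p_i,\xi_l)]_{i,l=1}^j\big|,
\]
the maximum being over all choices of points. We call the ratios $M_{j+1}/M_j$ the \emph{pivots} of $k$.

\begin{lemma}[Pivots]\label{piv-l}
Suppose $M_j>0$, and let $\mathsf K=[k(p_i,\xi_l)]$ attain $M_j$.
\begin{enumerate}
\item[(i)] If $j\ge1$, the entries of $\mathsf K^{-1}$ have modulus at most $M_{j-1}/M_j$.
\item[(ii)] There are continuous functions $\lambda_l$ such that $\big|k(p,\xi)-\sum_{l=1}^j\lambda_l(\xi)k(p,\xi_l)\big|\le M_{j+1}/M_j$ for all $p,\xi$.
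\end{enumerate}
\end{lemma}

\noindent
\textbf{Outline of the linear argument.} We work on $P_n=[-n,n]\times[-n,0]$ with $n$ a large integer. A \emph{slow solution} is a linear combination of fewer than $n$ functions $G(\cdot,\cdot;\xi_l,t_0)$, with distinct $\xi_l$ and a common time $t_0<-n$. A small pivot shows that every solution is a slow solution plus an exponentially small tail. A large pivot then provides a finite-dimensional input that cancels the slow part at more than $n$ points. Counting zeros turns this into an estimate.

\subsection{The slow part and the tail}

\begin{lemma}[Splitting]\label{split-l}
For every $K\ge1$ there are $R,n_0\ge1$, depending only on $K$ and $\mu$, with the following property. Let $n\ge n_0$, and let $u$ solve \eqref{lin} near $[-Rn,Rn]\times[-Rn,0]$, with $|u|\le1$ on this rectangle. Then there is a slow solution $v$ such that $|u-v|\le e^{-Kn}$ on $P_n$.
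\end{lemma}

\begin{proof}
Set $\kappa=\min\{\frac1{8\mu},\frac1{4C_0},1\}$. Choose $A\ge8$ and then $R\ge A$ so that
\begin{equation}\label{AR}
e\,(4/A)^{\kappa/2}\le e^{-K-1},\qquad (R-1)^2\ge2C_0A(K+1).
\end{equation}
Let $t_0=-An$.

\emph{Step 1: reduction to the line.} Define
\[
\tilde u(x,t)=\int_{|\xi|\le Rn}G(x,t;\xi,t_0)u(\xi,t_0)\,d\xi,\qquad
Z(x,t)=\int_{|\xi|>Rn}G(x,t;\xi,t_0)\,d\xi.
\]
For $|x|\le Rn$, the difference $u-\tilde u$ vanishes at time $t_0$ and is bounded by $2$. By \eqref{gauss}, $Z\ge c$ on $x=\pm Rn$. The weak maximum principle gives $|u-\tilde u|\le2Z/c$. Using \eqref{gauss} and \eqref{AR}, we find
\begin{equation}\label{loc}
|u-\tilde u|\le Ce^{-\frac{(R-1)^2n}{2C_0A}}\le Ce^{-(K+1)n}\quad\text{on }P_n.
\end{equation}

\emph{Step 2: contraction of volumes.} Fix distinct $\xi_1,\dots,\xi_n$. For $t_0+1\le t\le-2n$, put
\[
\vartheta=\kappa x^2/|t|,\qquad w_l=e^{-\vartheta}G(\cdot,\cdot;\xi_l,t_0),\qquad \Gamma(t)=\det\big[(w_i(t),w_l(t))_{L^2}\big].
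\]
The $w_l(t)$ are independent by Lemma \ref{tp-l}, so $\Gamma>0$. Every linear combination $w$ of the $w_l$ satisfies
\[
\frac{d}{dt}\no{w}_{L^2}^2=-2\int aw_x^2-2\int(\vartheta_t-a\vartheta_x^2)w^2\le-\kappa\int\Big(w_x^2+\frac{x^2}{t^2}w^2\Big),
\]
because $\vartheta_t=\kappa x^2/t^2$ and $a\vartheta_x^2\le4\mu\kappa^2x^2/t^2$.

At almost every $t$, the ratio $\Gamma'/\Gamma$ is the sum of these derivatives over $n$ fixed combinations that are orthonormal at that time. The operator $-\partial_x^2+x^2/t^2$ has eigenvalues $(2j-1)/|t|$, $j\ge1$, and the first $n$ of them add up to $n^2/|t|$. The min-max principle gives $\Gamma'/\Gamma\le-\kappa n^2/|t|$. Moreover, $\Gamma(t_0+1)\le C^n$ by \eqref{gauss} and Hadamard's inequality. Hence
\begin{equation}\label{vol}
\Gamma(-2n)\le C^n\Big(\frac{2n}{An-1}\Big)^{\kappa n^2}\le C^n(4/A)^{\kappa n^2}.
\end{equation}

\emph{Step 3: a small pivot.} Consider $k(p,\xi)=G(p;\xi,t_0)$ on $P_n\times[-Rn,Rn]$. All its $M_j$ are positive by Lemma \ref{tp-l}. We have
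\[
k(p,\xi_l)=(g_p,w_l(-2n))_{L^2},\qquad g_p(\eta)=G(p;\eta,-2n)\,e^{\kappa\eta^2/(2n)}.
\]
For $p=(x,t)\in P_n$, the inequality $\eta^2\le2(x-\eta)^2+2n^2$ and \eqref{gauss} give
\[
g_p(\eta)\le C_0n^{-1/2}e^{n}e^{-(x-\eta)^2/(4C_0n)}.
\]
Thus $\no{g_p}_{L^2}\le Ce^n$. The Cauchy-Schwarz inequality for Gram determinants yields $|\det[k(p_i,\xi_l)]|\le(Ce^n)^n\Gamma(-2n)^{1/2}$. By \eqref{vol} and \eqref{AR}, we get $M_n^{1/n}\le Ce^{-(K+1)n}$.

Since $M_n$ is the product of the first $n$ pivots, there is $0\le j<n$ with $M_{j+1}/M_j\le Ce^{-(K+1)n}$. Integrate the approximation in Lemma \ref{piv-l}(ii) against $u(\xi,t_0)$. This gives a slow solution $v$ with $|\tilde u-v|\le CRne^{-(K+1)n}$ on $P_n$. Together with \eqref{loc}, this proves the lemma for large $n$.
\end{proof}

\subsection{Cancellation of the slow part by a finite-dimensional input}

\begin{lemma}[Estimate for slow solutions]\label{slow-l}
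Let $v$ be a slow solution, and let $E,S\subset[-n,n]$ have measure at least $n/2$. Then
\[
\inf_S|v(\cdot,-n)|\le e^{C_1n}\sup_E|v(\cdot,0)|.
\]
\end{lemma}

\begin{proof}
Cut $S$ into $4n$ consecutive pieces of equal measure and keep every second one. We obtain ordered sets $S_1,\dots,S_{2n}$ whose measures and mutual distances are at least $\frac18$. In the same way, choose $x_1<\dots<x_{2n}$ in $E$ with gaps at least $\frac18$. Consider the matrix
\[
k(i,l)=\frac1{|S_l|}\int_{S_l}G(x_i,0;\xi,-n)\,d\xi,\qquad 1\le i,l\le2n.
\]
Its determinant is an average of the determinants in Lemma \ref{tp-l}. Hence $M_{2n}\ge e^{-Cn^2}$, and $M_j>0$ for $j\le2n$. Also $M_n\le n!\,C_0^n$. Therefore, for some $n<j\le2n$,
\[
M_{j-1}/M_j\le(M_n/M_{2n})^{1/n}\le e^{Cn}.
\]
By Lemma \ref{piv-l}(i), there is a combination $w$ of $j$ of the functions $|S_l|^{-1}\mathbf 1_{S_l}$ such that $U(0,-n)w=-v(\cdot,0)$ at $j$ of the points $x_i$, and
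\[
\sup|w|\le16n\,e^{Cn}\sup_E|v(\cdot,0)|.
\]
Set $f=v(\cdot,-n)+w$. Then $U(0,-n)f$ has more than $n$ zeros.

It remains to show that $\inf_S|v(\cdot,-n)|\le\sup|w|$. Suppose not. Then $v\ne0$, and $v(\cdot,-n)$ has fewer than $n$ zeros by Lemma \ref{tp-l}. Since $w$ vanishes outside $S$, the function $f$ has the sign of $v(\cdot,-n)$ at every point. So, up to finitely many points, $\R$ is the union of $m\le n$ ordered intervals $I_l$ on which $f$ has a constant sign $\sigma_l=\pm1$.

For any $\eta_1<\dots<\eta_m$, the matrix $\big[\int_{I_l}G(\eta_i,0;\xi,-n)|f(\xi)|\,d\xi\big]$ has positive determinant, again by Lemma \ref{tp-l}. It maps the vector $(\sigma_l)$ to the values of $U(0,-n)f$ at the $\eta_i$, so these values are not all zero. Thus $U(0,-n)f$ has fewer than $m\le n$ zeros, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{uc-p}}
Fix $K=C_1+2$ and the corresponding $R,n_0$. For $u$ as in Lemma \ref{split-l} and $E,S$ as in Lemma \ref{slow-l}, the two lemmas give
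\begin{equation}\label{step}
\inf_S|u(\cdot,-n)|\le e^{C_1n}\sup_E|u(\cdot,0)|+e^{-n}.
\end{equation}

The sequence $(u_k)$ is locally bounded and equicontinuous. It suffices to show that any locally uniform limit $u$ of a subsequence is zero. We know that $u=0$ on $J\times(0,\tau)$. Let $N_t$ be the zero set of $u(\cdot,t)$. Call $Q=[x_0-\rho,x_0+\rho]$ \emph{good} if
\[
[x_0-R\rho,x_0+R\rho]\subset I\qquad\text{and}\qquad |Q\cap N_t|\ge\rho/2\ \text{ for all }t\in(0,\tau).
\]

Let $Q$ be good, let $t\in(0,\tau)$, and let $S\subset Q$ have measure at least $\rho/2$. For large $n$, the functions
\[
(X,s)\mapsto u_k\Big(x_0+\frac{\rho X}{n},\ t+\frac{\rho^2(s+n)}{n^2}\Big)
\]
solve equations of the form \eqref{lin} near $[-Rn,Rn]\times[-Rn,0]$. They are bounded there by a number $M$ independent of $k$ and $n$. Apply \eqref{step} to the rescaled images of $S$ and $Q\cap N_{t+\rho^2/n}$, and let $k\to\infty$. We obtain $\inf_S|u(\cdot,t)|\le Me^{-n}$ for all large $n$, so this infimum is zero.

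Consequently, each set $Q\cap\{|u(\cdot,t)|>\delta\}$ with $\delta>0$ has measure less than $\rho/2$. Hence $|Q\setminus N_t|\le\rho/2$ for all $t$. It follows that every closed subinterval of $Q$ of length $\rho$ is good. By iteration, every point of $Q$ lies in arbitrarily short good intervals. Since $u$ is continuous, it vanishes on $Q\times(0,\tau)$.

Let $J'\supset J$ be the largest open subinterval of $I$ such that $u=0$ on $J'\times(0,\tau)$. If $J'$ had an endpoint in $I$, a short interval centered there would be good, contradicting maximality. Thus $J'=I$. \qed

\section{Approximate controllability of the nonlinear problems}\label{app-s}

\noindent
\textbf{Outline of the control design.} We consider the set $\cJ$ of profiles that can be added to any state in an arbitrarily short time. If $\cJ$ contains all functions supported in a ball, then that ball can serve as a control region (Section \ref{jump-s}). From it we can create any radial profile in a larger concentric ball (Section \ref{rad-s}). Moving the center then gives all profiles in the larger ball, and a chain of balls exhausts $\Omega$ (Section \ref{sat-s}).

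\subsection{A common formulation}\label{setting-s}
For \eqref{F}, let $\D$ be the identity, let $\Phi=\phi$, and equip $H$ with $(u,v)_H=\langle u,(-\Delta)^{-1}v\rangle$, where $\Delta$ is the Dirichlet Laplacian. For \eqref{G}, let $\D=\nabla$ and $\Phi(\xi)=\phi(|\xi|)\xi/|\xi|$, with $\Phi(0)=0$.

In both cases $\no{v}_V=\no{\D v}_{L^2}$, the embedding $V\subset H$ is compact and dense, and $L^2(\Omega)\subset H$ continuously. We identify $H$ with its dual, so that $V\subset H\subset V'$, and set
\[
\langle\cA y,v\rangle=\int_\Omega\Phi(\D y)\cdot\D v,\qquad
\cW_\tau=L^2(0,\tau;V)\cap H^1(0,\tau;V')\subset C([0,\tau];H).
\]
Both problems then read $y'+\cA y=h$.

The operator $\cA$ is monotone, continuous and of linear growth, and $\langle\cA y,y\rangle\ge c\no{y}_V^2-C$. Hence, for $y_0\in H$ and $f\in L^2(0,\tau;H)$, the equation $y'+\cA y=f$ has a unique solution $y(\cdot\,;y_0,f)\in\cW_\tau$ starting from $y_0$ \cite[Chapter 4]{Ba10}. Monotonicity gives
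\begin{equation}\label{contr}
\no{y(t;y_0,f)-y(t;\tilde y_0,\tilde f)}_H\le\no{y_0-\tilde y_0}_H+\int_0^t\|f-\tilde f\|_H.
\end{equation}

We also use the averaged nonlinearity
\[
\phi_*(s)=\frac1\ell\int_0^\ell\big(\phi(s+\sigma)-\phi(\sigma)\big)\,d\sigma.
\]
By \eqref{hyp}, it is $C^1$ and satisfies $\phi_*(0)=0$, $\Lambda^{-1}\le\phi_*'\le\Lambda$ and $|\phi_*-\phi|\le\Lambda\ell$. Define $\Phi_*$ and $\cA_*$ from $\phi_*$ as above. Then $\Phi_*(\xi)=\beta(\xi)\xi$ for a continuous scalar function $\beta$ with values in $[\Lambda^{-1},\Lambda]$. The Jacobian of $\Phi_*$ is symmetric, with eigenvalues in the same interval. Therefore
\begin{equation}\label{Astar}
\begin{gathered}
\langle\cA_*u-\cA_*v,u-v\rangle\ge\Lambda^{-1}\no{u-v}_V^2,\\
\no{\cA_*u-\cA_*v}_{V'}\le\Lambda\no{u-v}_V,\qquad
\no{\cA_*u-\cA u}_{V'}\le\Lambda\ell|\Omega|^{1/2}.
\end{gathered}
\end{equation}

\subsection{Superposition in short time}\label{jump-s}

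The point of the next estimate is that its right side does not involve the size of $Y$ or $f$.

\begin{lemma}[Superposition]\label{sup-l}
Let $Y\in\cW_\tau$ satisfy $Y(0)=0$ and $Y'+\cA_*Y=f+g$, where $f\in L^2(0,\tau;H)$ and $g\in L^2(0,\tau;V')$. Then, for all $y_0\in H$ and $\zeta\in V$,
\[
\no{y(\tau;y_0,f)-\zeta-Y(\tau)}_H^2\le\no{y_0-\zeta}_H^2+C\no{g}_{L^2(0,\tau;V')}^2+C\tau\big(1+\no{\zeta}_V^2\big),
\]
where $C$ depends only on $\Lambda$, $\ell$ and $|\Omega|$.
\end{lemma}

\begin{proof}
The function $e=y-\zeta-Y$ satisfies
\[
e'+\cA_*y-\cA_*(Y+\zeta)=(\cA_*y-\cA y)+\big(\cA_*Y-\cA_*(Y+\zeta)\big)-g.
\]
Pairing with $e$ and using \eqref{Astar}, we get
\[
\frac12\frac{d}{dt}\no{e}_H^2+\Lambda^{-1}\no{e}_V^2\le\big(C+\Lambda\no{\zeta}_V+\no{g}_{V'}\big)\no{e}_V.
\]
Apply Young's inequality and integrate in time.
\end{proof}

Let $\cJ$ be the set of $\psi\in H$ with the following property: for every $y_0\in H$ and $\eps>0$, there are $\tau\in[0,\eps]$ and $h\in L^2(\omega\times(0,\tau))$ such that
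\[
\no{y(\tau;y_0,h)-y_0-\psi}_H\le\eps.
\]
This set is closed in $H$. Concatenating controls shows that it is stable under addition. Moreover,
\begin{equation}\label{start}
L^2(\omega)\subset\cJ.
\end{equation}
Indeed, for $\psi\in C_c^\infty(\omega)$, apply Lemma \ref{sup-l} with $Y=t\psi/\tau$, $f=\psi/\tau$ and $g=\cA_*Y$. Then $\no{g}^2_{L^2(0,\tau;V')}\le\tau\Lambda^2\no{\psi}_V^2$. Choosing first $\zeta$ close to $y_0$ and then $\tau$ small, we find $\psi\in\cJ$. Density gives \eqref{start}.

\begin{lemma}[Change of control region]\label{rel-l}
Let $B\subset\Omega$ be a ball with $L^2(B)\subset\cJ$. Let $y_0\in H$, $f\in L^2(B\times(0,\tau))$ and $\delta>0$. Then there are $\tau'\le\tau+\delta$ and $h\in L^2(\omega\times(0,\tau'))$ such that
\[
\no{y(\tau';y_0,h)-y(\tau;y_0,f)}_H\le\delta.
\]
\end{lemma}

\begin{proof}
By \eqref{contr}, we may assume that $f\in C_c^\infty(B\times(0,\tau))$. Write $y=y(\cdot\,;y_0,f)$, $F(t)=\int_0^tf$ and $t_i=i\tau/m$. Let $F_m=F(t_i)$ on $[t_i,t_{i+1})$. Let $y_m$ be the right-continuous trajectory that starts from $y_0$, evolves without control between the $t_i$, and jumps by $F(t_i)-F(t_{i-1})$ at $t_i$ for $1\le i\le m$.

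The function $e=(y-F)-(y_m-F_m)$ is continuous in $H$, with $e(0)=0$ and $e'=\cA y_m-\cA y$. Put
\[
\Theta=\langle\cA y-\cA y_m,y-y_m\rangle\ge0.
\]
By \eqref{Astar}, $\Theta\ge\Lambda^{-1}\no{y-y_m}_V^2-C\no{y-y_m}_V$. It follows that $\no{y-y_m}_V$, and hence also $\no{\cA y-\cA y_m}_{V'}$, is at most $C(1+\Theta)$. Since $\no{F-F_m}_V=O(1/m)$ uniformly in time, we have for large $m$
\[
\frac12\frac{d}{dt}\no{e}_H^2=-\Theta+\langle\cA y-\cA y_m,F-F_m\rangle\le-\Theta+\frac{C_f}{m}(1+\Theta)\le\frac{C_f}{m}.
\]
As $F_m(\tau)=F(\tau)$, we can fix $m$ with $\no{y_m(\tau)-y(\tau)}_H\le\delta/2$.

Each of the $m$ jumps belongs to $\cJ$. It can therefore be realized from the current state by a control in $\omega$, with duration and error at most $\delta/(2m)$. By \eqref{contr}, the uncontrolled stretches do not increase these errors.
\end{proof}

\subsection{Control of radial solutions}\label{rad-s}

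\begin{proposition}[Radial profiles]\label{rad-p}
Let $B\subset B'\Subset\Omega$ be concentric open balls, let $\psi\in L^2(B')$ be radial, and let $\tau,\delta>0$. Then there are $Y\in\cW_\tau$, $f\in L^2(B\times(0,\tau))$ and $g$ such that
\[
Y'+\cA_*Y=f+g,\qquad Y(0)=0,\qquad \no{Y(\tau)-\psi}_H+\no{g}_{L^2(0,\tau;V')}\le\delta.
\]
\end{proposition}

\begin{proof}
Place the center at the origin. Take a concentric ball $B''$ with $B'\Subset B''\Subset\Omega$, let $\Sigma=B''\setminus\overline{B'}$, and fix $\eps>0$. In Steps 1 and 2, the spaces $V,H,\cW_\tau$ and the operator $\cA_*$ refer to the domain $B''$.

Let $\mathcal U$ be the space of radial functions in $L^2(B\times(0,\tau))$. Given $f\in\mathcal U$ and a measurable radial coefficient $b(x,t)\in[\Lambda^{-1},\Lambda]$, let $Y\in\cW_\tau$ solve the linear problem
\begin{equation}\label{frozen}
\frac{d}{dt}(Y,v)_H+\int_{B''}b\,\D Y\cdot\D v=(f,v)_H\quad(v\in V),\qquad Y(0)=0.
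\end{equation}
It is radial by uniqueness. Define
\[
L_bf=\big(Y(\tau),\ \D Y|_{\Sigma\times(0,\tau)}\big)\in H\times L^2(\Sigma\times(0,\tau)),
\]
where the second component is vector-valued in the case of \eqref{G}.

\emph{Step 1: a control bound independent of $b$.} We claim that there is $M$ such that, for every $b$, some $f\in\mathcal U$ satisfies
\begin{equation}\label{unif}
\no{f}_{\mathcal U}\le M,\qquad \no{L_bf-(\psi,0)}\le\eps.
\end{equation}
Otherwise, for each $k\in\mathbb N$ there is $b_k$ such that $(\psi,0)$ lies at distance greater than $\eps$ from the closed convex set $L_{b_k}\{\no{f}_{\mathcal U}\le k\}$. Let $\nu_k=(p_k^\tau,q_k)$ be the unit vector pointing from the nearest point of this set to $(\psi,0)$. It is rotationally symmetric, and
\begin{equation}\label{sep}
(\psi,p_k^\tau)_H\ge\eps+k\no{L_{b_k}^*\nu_k}_{\mathcal U}.
\end{equation}
Let $p_k\in\cW_\tau$ solve the adjoint problem
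\[
-\frac{d}{dt}(p_k,v)_H+\int_{B''}b_k\,\D p_k\cdot\D v=\int_\Sigma q_k\cdot\D v\quad(v\in V),\qquad p_k(\tau)=p_k^\tau.
\]
The $p_k$ are radial and bounded in $\cW_\tau$.

Put $z_k=(-\Delta)^{-1}p_k$ in the case of \eqref{F} and $z_k=p_k$ in the case of \eqref{G}. Then $(v,p_k)_H=\int vz_k$ for $v\in L^2(B'')$. Testing \eqref{frozen} with $p_k$ shows that $L_{b_k}^*\nu_k=z_k|_{B\times(0,\tau)}$. By \eqref{sep}, $z_k\to0$ in $L^2(B\times(0,\tau))$.

Pass to a subsequence along which $p_k$ converges weakly in $\cW_\tau$. The traces $p_k(\tau)$ then converge weakly in $H$. The corresponding weak limit $z$ of $z_k$ satisfies
\begin{equation}\label{zlim}
z\in C([0,\tau];L^2(B'')),\qquad z=0\ \text{ in }B\times(0,\tau),\qquad \int\psi\,z(\tau)\ge\eps.
\end{equation}

Now let $r=|x|$ range between half the radius of $B$ and the radius of $B'$. In the case of \eqref{F}, we have $z_k\in L^2(0,\tau;H^2(B''))$ and $\partial_tz_k+b_k\Delta z_k=0$ in $B'$. With $ds=r^{1-d}dr$, this reads $\partial_tz_k+b_kr^{2-2d}\partial_s^2z_k=0$. Hence $u_k=\partial_sz_k$ solves
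\[
\partial_tu_k+\partial_s\big(b_kr^{2-2d}\partial_su_k\big)=0.
\]
In the case of \eqref{G}, we have $\partial_tz_k+\dv(b_k\nabla z_k)=0$ in $B'$. With $ds=r^{d-1}dr$, the function $u_k=z_k$ solves
\[
\partial_tu_k+\partial_s\big(b_kr^{2d-2}\partial_su_k\big)=0.
\]
In both cases the $u_k$ are bounded in $L^2$, and they tend to zero in distributions where $r$ is less than the radius of $B$. After reversing time, Proposition \ref{uc-p} gives $u_k\to0$ in the whole annulus. Thus $\partial_sz=0$ there in the first case, and $z=0$ there in the second. Since $z=0$ in $B$, we conclude in both cases that $z=0$ in $B'\times(0,\tau)$. This contradicts \eqref{zlim} and proves the claim.

\emph{Step 2: a fixed point for the control.} Let $\mathcal K$ be the closed ball of radius $M$ in $\mathcal U$. With the weak topology, it is compact, convex and metrizable. For $f\in\mathcal K$, let $Y[f]$ solve $Y'+\cA_*Y=f$ with $Y(0)=0$. It is radial by uniqueness, and so is $b[f]=\beta(\D Y[f])$. The set
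\[
\mathcal F(f)=\big\{\tilde f\in\mathcal K:\ \|L_{b[f]}\tilde f-(\psi,0)\|\le\eps\big\}
\]
is convex, and it is nonempty by \eqref{unif}.

We check that $\mathcal F$ has closed graph. Let $f_k\rightharpoonup f$ and $\tilde f_k\rightharpoonup\tilde f$ with $\tilde f_k\in\mathcal F(f_k)$. The $Y[f_k]$ are bounded in $\cW_\tau$, so they are relatively compact in $L^2(0,\tau;H)$ by the Aubin-Lions lemma. Hence
\[
\Lambda^{-1}\int_0^\tau\no{Y[f_k]-Y[f]}_V^2\le\int_0^\tau(f_k-f,\,Y[f_k]-Y[f])_H\longrightarrow0.
\]
Therefore $b[f_k]\to b[f]$ in measure. The solutions of \eqref{frozen} with data $(b[f_k],\tilde f_k)$ are bounded in $\cW_\tau$, and each of their weak limits solves \eqref{frozen} with data $(b[f],\tilde f)$. Thus $L_{b[f_k]}\tilde f_k\rightharpoonup L_{b[f]}\tilde f$, which gives $\tilde f\in\mathcal F(f)$.

By the Kakutani-Fan theorem \cite{Fa52}, there is $f\in\mathcal F(f)$. Since $\Phi_*(\xi)=\beta(\xi)\xi$, the function $Y_1=Y[f]$ solves \eqref{frozen} with data $(b[f],f)$. Hence
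\begin{equation}\label{Y1}
\no{Y_1(\tau)-\psi}_H\le\eps,\qquad \no{\D Y_1}_{L^2(\Sigma\times(0,\tau))}\le\eps.
\end{equation}

\emph{Step 3: return to $\Omega$.} Take $\chi\in C_c^\infty(B'')$ equal to $1$ near $\overline{B'}$, and extend $Y=\chi Y_1$ by zero. Then $Y(0)=0$ and $Y(\tau)-\psi=\chi(Y_1(\tau)-\psi)$. So $\no{Y(\tau)-\psi}_H\le C\eps$, with $C$ independent of $\eps$.

Let $v\in V$. In the case of \eqref{F}, put $\zeta=(-\Delta)^{-1}v$ on $\Omega$ and test the equation of $Y_1$ with $-\Delta(\chi\zeta)$. In the case of \eqref{G}, test it with $\chi v$. Since $\chi f=f$, we obtain $Y'+\cA_*Y=f+g$, where respectively
\begin{align*}
\langle g,v\rangle&=\int_\Sigma\big[\phi_*(Y_1)\Delta(\chi\zeta)-\phi_*(\chi Y_1)\Delta\zeta\big],\\
\langle g,v\rangle&=\int_\Sigma\big[\Phi_*(\nabla(\chi Y_1))\cdot\nabla v-\Phi_*(\nabla Y_1)\cdot\nabla(\chi v)\big].
\end{align*}
Both expressions are bounded by $C\no{\D Y_1}_{L^2(\Sigma)}\no{v}_V$. For the second we use Poincar\'e's inequality in $\Sigma$, which applies because $Y_1=0$ on $\partial B''$. By \eqref{Y1}, $\no{g}_{L^2(0,\tau;V')}\le C\eps$, and in particular $Y\in\cW_\tau$. It remains to take $\eps$ small.
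\end{proof}

\subsection{From radial profiles to all states (Proof of Theorem \ref{app-t})}\label{sat-s}

Let $B\subset B'\Subset\Omega$ be concentric balls, and suppose that $L^2(B)\subset\cJ$. We show that $L^2(B')\subset\cJ$.

First, every radial $\psi\in L^2(B')$ belongs to $\cJ$. Indeed, let $y_0\in H$ and $\zeta\in V$. Proposition \ref{rad-p} and Lemma \ref{sup-l} provide $f\in L^2(B\times(0,\tau))$ with
\[
\no{y(\tau;y_0,f)-y_0-\psi}_H\le2\no{y_0-\zeta}_H+C\delta+C\sqrt\tau\,\big(1+\no{\zeta}_V\big).
\]
Choose $\zeta$ close to $y_0$, and then $\tau$ and $\delta$ small. Lemma \ref{rel-l} replaces $f$ by a control in $\omega$, so $\psi\in\cJ$.

Next we move the center. Say that $B'=\{|x|<\rho\}$. Let $\psi(x)=\eta(|x|^2)$, where $\eta\in C^\infty([0,\infty))$ is supported in $[0,\rho^2)$. For small $x_0$, the ball $x_0+B'$ is compactly contained in $\Omega$, and $B$ contains a ball centered at $x_0$. By the previous paragraph, all real multiples of $\psi(\cdot-x_0)$ belong to $\cJ$. Since $\cJ$ is closed and stable under addition, it contains the closed linear span of these translates. In particular, it contains all linear combinations of derivatives of $\psi$.

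For a homogeneous harmonic polynomial $P$ of degree $m$, Hobson's formula \cite{Ho31} states that
\[
P(\partial)\big[\eta(|x|^2)\big]=2^m\eta^{(m)}(|x|^2)P(x).
\]
Here $\eta^{(m)}$ can be any smooth function supported in $[0,\rho^2)$, as one sees by integrating $m$ times from $+\infty$. By the completeness of spherical harmonics, finite sums of such products are dense in $L^2(B')$. (For $d=1$, the polynomials are $1$ and $x$.) Hence $L^2(B')\subset\cJ$.

Let $O$ be the set of centers of balls $B\subset\Omega$ with $L^2(B)\subset\cJ$. It contains $\omega$ by \eqref{start}. We have just shown that, together with any point $x$, it contains the open ball of radius $\operatorname{dist}(x,\partial\Omega)$ about $x$. Thus $O$ is open and relatively closed in $\Omega$, and so $O=\Omega$. A partition of unity gives $C_c^\infty(\Omega)\subset\cJ$. Therefore
\[
\cJ=H.
\]

Write $\mathcal T(t)y_0=y(t;y_0,0)$. Given $y_0,y_1$ and $\eps$, choose $\sigma\in(0,T)$ such that $\no{\mathcal T(t)y_1-y_1}_H\le\eps/2$ for $t\le\sigma$. Apply no control until time $T-\sigma$. Since $\cJ=H$, we can then come within $\eps/2$ of $y_1$ in time at most $\sigma$. Apply no control for the remaining time. By \eqref{contr}, $\no{y(T)-y_1}_H\le\eps$.

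Finally, suppose that $\phi$ is bi-Lipschitz. Then $\cA:V\to V'$ is Lipschitz and strongly monotone, so it is a homeomorphism. Hence $\cA^{-1}(H)$ is dense in $V$, and we may assume that $\cA y_1\in H$. The part of $\cA$ in $H$ is the subdifferential of a convex lower semicontinuous function. By \cite[Theorems 3.1 and 3.2]{Br73}, for $w\in H$ and $t>0$,
\[
\no{\cA\mathcal T(t)w}_H\le\no{\cA y_1}_H+t^{-1}\no{w-y_1}_H,\qquad
\no{\mathcal T(t)y_1-y_1}_H\le t\no{\cA y_1}_H.
\]
At time $T-t$, reach a state $w$ with $\no{w-y_1}_H\le t$, and then switch the control off. We obtain
\[
c\no{y(T)-y_1}_V^2\le\big(\cA y(T)-\cA y_1,\,y(T)-y_1\big)_H\le2t\big(1+\no{\cA y_1}_H\big)^2.
\]
Taking $t$ small completes the proof. \qed

\section{Null controllability}\label{null-s}

Theorem \ref{app-t} reduces Theorem \ref{null-t} to initial states that are small in $H$. The local results quoted in the introduction need stronger norms and smoother coefficients, so we argue directly. We iterate over shrinking time intervals, in the manner of \cite{LTT13,ACU22}.

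We use the known cost of controlling the heat equation \cite{FI96,FZ00a}. If $\partial\Omega$ is $C^2$ and $0<\tau\le1$, then for each $W_0\in L^2(\Omega)$ there is $h\in L^2(\omega\times(0,\tau))$ such that the Dirichlet solution of $W_t-a_0\Delta W=h$, $W(0)=W_0$, satisfies
\begin{equation}\label{heat}
W(\tau)=0,\qquad \no{h}_{L^2}\le e^{C/\tau}\no{W_0}_{L^2}.
\end{equation}
In this section, constants depend only on $\Omega$, $\omega$ and $\phi$, unless stated otherwise.

\subsection{One step of the iteration}
We may decrease $\theta$ so that $\theta\le2/d$. By \eqref{hyp}, \eqref{hyp0} and the monotonicity of $\phi$, for all $\xi$,
\begin{equation}\label{near0}
\Phi(\xi)\cdot\xi\ge c|\xi|^2,\qquad |\Phi(\xi)-a_0\xi|\le C|\xi|^{1+\theta}.
\end{equation}

\begin{lemma}[Superlinear contraction]\label{it-l}
Let $\gamma=1+\theta/2$. For $y_0\in H$ and $0<\tau\le1$, there is $h\in L^2(\omega\times(0,\tau))$ such that
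\[
\no{h}_{L^2}\le e^{C/\tau}\no{y_0}_H,\qquad \no{y(\tau;y_0,h)}_H\le e^{C/\tau}\no{y_0}_H^{\gamma}.
\]
\end{lemma}

\begin{proof}
By \eqref{near0}, the uncontrolled solution satisfies $\int_0^\tau\no{y}_V^2\le C\no{y_0}_H^2$. Hence there is $t_1\in(0,\tau/2)$ with $\no{y(t_1)}_V\le C\tau^{-1/2}\no{y_0}_H$. Let $h=0$ on $(0,t_1)$. On $(t_1,\tau)$, take $h$ and $W$ from \eqref{heat} with $W(t_1)=y(t_1)$. Then
\[
X:=\no{y(t_1)}_V+\no{h}_{L^2}\le e^{C/\tau}\no{y_0}_H.
\]

All space-time norms below are taken over $(t_1,\tau)$. The energy estimates for the heat equation bound $\D W$ in $L^\infty L^2\cap L^2H^1$ by $CX$. By the Gagliardo-Nirenberg inequality, $\no{\D W}_{L^{2+4/d}}\le CX$. By \eqref{near0}, we can therefore write
\[
W'+\cA W=h+g,\qquad \no{g}_{L^2V'}\le C\no{\D W}_{L^{2+2\theta}}^{1+\theta}\le CX^{1+\theta}.
\]
The first inequality in \eqref{near0} also gives $\no{y}_{L^2V}\le CX$. Since $\cA$ is monotone and $W(\tau)=0$,
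\[
\tfrac12\no{y(\tau)}_H^2\le\no{g}_{L^2V'}\no{y-W}_{L^2V}\le CX^{2+\theta}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{null-t}}
Let $T_1=\min\{1,T/2\}$. Divide $[T-T_1,T)$ into consecutive intervals of lengths
\[
\tau_k=\frac{T_1}{(k+1)(k+2)},\quad k\ge0,
\]
and use the control of Lemma \ref{it-l} on each of them. Let $\eps_k$ be the $H$ norm of the state at the start of the $k$th interval. Then $\eps_{k+1}\le e^{C_2(k+2)^2}\eps_k^\gamma$, where $C_2$ also depends on $T_1$. Therefore
\[
\gamma^{-k}\log\eps_k\le\log\eps_0+C_2\sum_{j\ge0}(j+2)^2\gamma^{-j-1}.
\]
The series converges. By Theorem \ref{app-t}, a control on $(0,T-T_1)$ makes $\eps_0$ so small that the right side is at most $-1$. Then $\eps_k\le e^{-\gamma^k}$.

The control on the $k$th interval has norm at most $e^{C_2(k+2)^2-\gamma^k}$. So the concatenated control belongs to $L^2(\omega\times(0,T))$. The corresponding solution lies in $C([0,T];H)$, and $\no{y(T)}_H=\lim\eps_k=0$. \qed

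\appendix

\section{Minors of the fundamental solution}\label{tp-s}

We prove Lemma \ref{tp-l}. Let $\mathcal C=\{x\in\R^N:x_1<\dots<x_N\}$. For $x,\xi\in\mathcal C$, write $\mathcal G(x,t;\xi,s)=\det[G(x_i,t;\xi_l,s)]$.

We first recall why $\mathcal G\ge0$, which is the theorem of Karlin and McGregor \cite{KM59}. Take smooth $f_1,\dots,f_N\ge0$ with disjoint compact supports, in increasing order, and set
\[
\Psi(x,t)=\det\big[(U(t,s)f_l)(x_i)\big].
\]
This is a finite-energy solution of $\Psi_t=\sum_i\partial_i(a(x_i,t)\partial_i\Psi)$. It vanishes on $\partial\mathcal C$ by antisymmetry, and its initial value in $\mathcal C$ is $\prod_if_i(x_i)\ge0$. The weak maximum principle gives $\Psi\ge0$ in $\mathcal C$. Letting $f_l$ tend to the Dirac mass at $\xi_l$, we get $\mathcal G\ge0$.

For the lower bound, let $\rho>0$ be a lower bound for the gaps of $x$ and $\xi$. Let $\alpha\in(0,\frac12]$ be a constant, depending only on $\mu$, that is fixed below. Divide $[s,t]$ into $m$ steps of length $\delta=(t-s)/m$, with $m$ so large that
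\begin{equation}\label{m}
\sqrt\delta\le\alpha\rho,\qquad \max_i|x_i-\xi_i|/m\le\sqrt\delta/2.
\end{equation}
For $0\le k\le m$, let $Q_k\subset\mathcal C$ be the cube with center $\xi+\frac km(x-\xi)$ and side $\sqrt\delta/2$.

If $\eta\in Q_k$ and $\eta'\in Q_{k-1}$, then $|\eta_i-\eta_i'|\le\sqrt\delta$, and $|\eta_i-\eta_l'|\ge|i-l|\rho/2$ for $i\ne l$. Consider the matrix $[G(\eta_i,s+k\delta;\eta_l',s+(k-1)\delta)]$. By \eqref{gauss}, its diagonal entries are at least $2c\delta^{-1/2}$, where $2c=C_0^{-1}e^{-C_0}$. The off-diagonal entries in each row add up to at most
\[
2C_0\delta^{-1/2}\sum_{j\ge1}e^{-j^2/(4C_0\alpha^2)}\le c\delta^{-1/2},
\]
provided that $\alpha$ is small enough. By Gershgorin's theorem, all eigenvalues have modulus at least $c\delta^{-1/2}$. The determinant is nonnegative, so it is at least $(c\delta^{-1/2})^N$.

The Cauchy-Binet formula states that
\[
\mathcal G(x,t;\xi,s)=\int_{\mathcal C}\mathcal G(x,t;\eta,r)\,\mathcal G(\eta,r;\xi,s)\,d\eta,\qquad s<r<t.
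\]
Apply it $m-1$ times and restrict the integrations to the cubes $Q_1,\dots,Q_{m-1}$. This gives
\[
\mathcal G(x,t;\xi,s)\ge(c\delta^{-1/2})^{Nm}(\sqrt\delta/2)^{N(m-1)}\ge\delta^{-N/2}(c/2)^{Nm}>0.
\]
Under the additional assumptions of the lemma, \eqref{m} holds with $\rho=\frac18$ and $m=m_0n$, for an integer $m_0$ depending only on $\mu$. Then $\delta\le1$, and $\mathcal G\ge e^{-CNn}$. \qed

\section{Maximal minors and pivots}\label{piv-s}

We prove Lemma \ref{piv-l}; compare \cite{GT01}. Part (i) follows from the cofactor formula for $\mathsf K^{-1}$, since each cofactor has modulus at most $M_{j-1}$.

Part (ii) is the definition of $M_1$ when $j=0$. For $j\ge1$, define $\lambda_l(\xi)$ as the solution of
\[
\sum_{l=1}^jk(p_i,\xi_l)\lambda_l(\xi)=k(p_i,\xi),\qquad 1\le i\le j.
\]
Border $\mathsf K$ with the row corresponding to $p$ and the column corresponding to $\xi$. From the last column, subtract the combination of the other columns with coefficients $\lambda_l(\xi)$. This shows that the bordered determinant equals
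\[
\Big(k(p,\xi)-\sum_{l=1}^j\lambda_l(\xi)k(p,\xi_l)\Big)\det\mathsf K.
\]
Its modulus is at most $M_{j+1}$, while $|\det\mathsf K|=M_j$. \qed

\end{document}
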